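\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^{n+1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[M\"obius rigidity]{M\"obius rigidity of hyperbolic space\\ and of conformally compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a simply connected negatively curved manifold is determined by the cross ratio on its boundary at infinity. Let $X$ be such a manifold, conformally compact and of dimension at least three. Let $Y$ be any complete simply connected manifold with pinched negative curvature and bounded geometry. We show that every homeomorphism $\partial X\to\partial Y$ preserving the cross ratio extends to an isometry. No asymptotic condition is placed on $Y$, and no group action is assumed. For $X$ hyperbolic space, this removes the sharp curvature bound from a theorem of Bourdon and the cocompact group from a theorem of Hamenst\"adt. The result holds more generally whenever the curvature of $X$ becomes isotropic at infinity, however slowly.
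\end{abstract}

\maketitle

\section{Introduction and Main Results}

Poincar\'e observed that a transformation of the round sphere preserving the cross ratio extends to an isometry of hyperbolic space. The cross ratio is a renormalized alternating sum of lengths of geodesics, and so it makes sense on the boundary of any simply connected manifold of pinched negative curvature \cite{Ot,Bo}. The \emph{M\"obius rigidity problem} asks whether Poincar\'e's observation persists in this generality. For maps that are equivariant under a cocompact group it is equivalent to the marked length spectrum conjecture of Burns and Katok \cite{BK,Ot}. For conformally compact manifolds it is the boundary rigidity problem at infinity, which also arises in the AdS/CFT correspondence \cite{PR,GGSU}.

Recall that $(X,g)$ is \emph{conformally compact} if $X$ is the interior of a compact manifold with boundary and $\rho^2g$ extends to a smooth metric on it, $\rho$ being a boundary defining function. The sectional curvatures then tend to a function $-\kappa^2<0$ on $\partial X$, which is constant in the asymptotically hyperbolic case. Curry and Nandi \cite{CN} analyzed the geodesics at infinity for general $\kappa$. They deduced that an isometry induces a smooth conformal map of the boundaries, and they named geometric inverse problems as a natural application of their work. In this paper we go in the converse direction, from a map of the boundaries to an isometry. Our main concern is to do so without knowing anything about the asymptotic geometry of the target.

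Earlier results restrict the target in one of three ways. Bourdon \cite{Bo} extended M\"obius embeddings of the boundary of a rank one symmetric space with maximal curvature $-1$, provided the target is CAT$(-1)$. This sharp bound cannot be arranged by scaling, since scaling changes the cross ratio. Hamenst\"adt \cite{Ha}, using the theorem of Besson, Courtois and Gallot \cite{BCG}, dispensed with the sharp bound for maps equivariant under a cocompact group. Her argument compares the volumes of the two quotients. Finally, one may assume that both metrics have the same form at infinity. For asymptotically hyperbolic metrics, Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU} recovered the Taylor series at the boundary and proved rigidity for analytic metrics and for deformations. Lefeuvre \cite{Le} treated negatively curved surfaces, Humbert and Mu\~noz-Thon \cite{HM} a fixed conformal class, and Eptaminitakis and Graham \cite{EG} the local X-ray transform of functions. For general targets Biswas constructed extensions that are almost isometric \cite{Bi1,Bi2}. His preprints \cite{Bi3,Bi4} address compactly supported changes of the metric and the two-dimensional case.

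\subsection{Main Results}

We call a Riemannian manifold \emph{admissible} if it is complete and simply connected, its sectional curvatures satisfy $-b^2\le K\le -a^2<0$, and every covariant derivative of its curvature tensor is bounded. The dimension, the numbers $a,b$ and the suprema of these derivatives will be called its \emph{bounds}. Universal covers of closed negatively curved manifolds are admissible. So are simply connected negatively curved conformally compact manifolds, for which the visual boundary $\partial X$ is the conformal infinity \cite[\S3.5]{CN}. The (logarithmic) \emph{cross ratio} of four distinct points of $\partial X$ is
\[
[p,p',q,q']=\lim\big(d(p_i,q_i)+d(p_i',q_i')-d(p_i,q_i')-d(p_i',q_i)\big),
\]
where $p_i,p_i',q_i,q_i'\in X$ tend to $p,p',q,q'$. A homeomorphism between boundaries is \emph{M\"obius} if it preserves the cross ratio. We begin with the model case.

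\begin{theorem}\label{thm:hyp}
Let $n\ge2$ and let $Y$ be admissible. Then every M\"obius homeomorphism $\partial\HH\to\partial Y$ extends to an isometry $\HH\to Y$.
\end{theorem}

The proof involves no comparison of volumes or entropies. In particular, it gives the marked length spectrum rigidity of closed real hyperbolic manifolds independently of \cite{BCG}.

We say that $X$ is \emph{asymptotically isotropic} if the difference between the largest and the smallest sectional curvature at $z$ tends to zero as $z\to\infty$. Every conformally compact manifold has this property \cite[\S1.1]{CN}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be admissible manifolds with $\dim X\ge3$. Suppose that $X$ is conformally compact or, more generally, asymptotically isotropic. Then every M\"obius homeomorphism $f:\partial X\to\partial Y$ extends to an isometry $X\to Y$.
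\end{theorem}

Thus, when $X$ is conformally compact, the existence of a conformal compactification of $Y$ is part of the conclusion. Combining the theorem with \cite{CN} we obtain:

\begin{corollary}\label{cor:cc}
Let $X$ and $Y$ be simply connected, negatively curved, conformally compact manifolds of dimension at least three.
\begin{itemize}
\item[(i)] Every M\"obius homeomorphism $\partial X\to\partial Y$ is a $\cC^\infty$ conformal diffeomorphism preserving $\kappa$.
\item[(ii)] If both are asymptotically hyperbolic, then every homeomorphism $\partial X\to\partial Y$ preserving the renormalized boundary distance of \cite{GGSU} extends to an isometry that is $\cC^\infty$ up to the boundary.
\end{itemize}
\end{corollary}

The method also applies when the anisotropy is small but does not decay.

\begin{theorem}\label{thm:pinched}
For every choice of bounds, with dimension at least three, there is $\delta>0$ with the following property. If $X$ and $Y$ are admissible within these bounds, and any two sectional curvatures of $X$ at the same point differ by at most $\delta$, then every M\"obius homeomorphism $\partial X\to\partial Y$ extends to an isometry.
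\end{theorem}

\begin{remark}
We do not settle the M\"obius rigidity problem for an arbitrary pair of admissible manifolds. We also make essential use of the bounds on the derivatives of the curvature.
\end{remark}

\subsection{Two Families of Examples}

Let $g_0$ be the Poincar\'e metric on the unit ball. For small $\eps$ the metric $e^{-2\eps z^1}g_0$ is negatively curved and conformally compact, with $\kappa=e^{\eps z^1}$. These metrics are modeled on the examples in \cite[\S1.2]{CN}. Next let $k(r)=2+\sin\log(1+r^2)$, and let $J''=k^2J$ with $J(0)=0$ and $J'(0)=1$. The sectional curvatures of $dr^2+J^2g_{S^n}$ lie in $[-9,-1]$ and equal $-k(r)^2+o(1)$. They have no limit along any ray, so this metric has no conformal compactification. Theorem~\ref{thm:main} applies to both families.

\subsection*{Outline of the Paper}

A M\"obius map induces a conjugacy of the geodesic flows. In Section~\ref{sec:conj} we give a criterion for this conjugacy to be smooth, and we prove estimates for the transport equation that require no decay at infinity. The main results are proved in Section~\ref{sec:proofs}. For Theorem~\ref{thm:hyp} the key point is that the geodesic equation of $\HH$ is linear in Minkowski space. An estimate of Paternain and Salo \cite{PS} then makes the conjugacy polynomial in the velocity, and a study of its leading term on complex null vectors produces a full set of Killing fields on $Y$. For Theorem~\ref{thm:main} we apply Theorem~\ref{thm:hyp} to limits at infinity. The failure of the conjugacy to come from an isometry then tends to zero. We show that it decays faster than any exponential, and next that it vanishes outside a compact set, where \cite{SUV2} takes over. The Carleman estimate needed for the vanishing is proved in an appendix.

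\section{The conjugacy of the geodesic flows}\label{sec:conj}

Throughout, $(X,g)$ and $(Y,g')$ are admissible of dimension $n+1\ge3$, with common bounds, and $f:\partial X\to\partial Y$ is a M\"obius homeomorphism. We use $f$ to identify the boundaries. A tensor field or a map is \emph{uniformly smooth} if each of its covariant derivatives is bounded (for a tensor field, including that of order zero). We write $r=d(o,\cdot)$ for the distance from a base point, and $C,c$ for positive constants that may change from line to line.

\subsection{Preliminary observations}

We recall some standard facts about an admissible manifold $M$. Their usual proofs \cite{HI,KH} involve only the bounds. The derivatives of the geodesic flow $\varphi_t$, of $\exp$ and of $\exp^{-1}$ grow at most exponentially with time or distance. We have $\nabla^2r\ge a(g-dr^2)$, and differentiating the Riccati equation shows that $dr$ is uniformly smooth on $\{r\ge1\}$.

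Let $\pi:SM\to M$ be the unit tangent bundle, $\alpha$ its contact form and $\bX$ the geodesic vector field. Then $\ker\alpha=E^u\oplus E^s$. These two bundles are uniformly H\"older, with some exponent $\nu\in(0,1]$, and $d\alpha$ pairs them with a uniformly bounded inverse. Their leaves $W^u(v)$, $W^s(v)$ are uniformly smooth and are interchanged by $v\mapsto-v$. They project to horospheres, whose induced metrics we use on the leaves. Two points of a horosphere at bounded distance in $M$ are at bounded distance in the horosphere. If $U(v)$ is the second fundamental form of the unstable horosphere, then $a\le U\le b$, and the unstable Jacobi fields satisfy $J'=UJ$.

The following construction is well known; see \cite{Ot,Bi1}.

\begin{lemma}\label{lem:conj}
The map $f$ induces a homeomorphism $\Phi:SX\to SY$ that preserves endpoints, commutes with the flows and with $v\mapsto-v$, preserves the stable and unstable foliations, and satisfies
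\begin{equation}\label{eq:rough}
|d(\pi\Phi v_1,\pi\Phi v_2)-d(\pi v_1,\pi v_2)|\le C .
\end{equation}
If $f$ is the boundary map of an isometry $F$, then $\Phi=dF$.
\end{lemma}

\begin{proof}
Let $\beta_p$ be the Busemann function of $p\in\partial X$ that vanishes at $o$, and put $\ell(p,q)=\min(\beta_p+\beta_q)$. The minimum is attained exactly on the geodesic from $p$ to $q$, and the cross ratio is the alternating sum of four values of $\ell$. Define $\beta'_p$ and $\ell'$ likewise on $Y$. Since $f$ is M\"obius, $D=\ell'-\ell$ has the form $c(p)+c(q)$, where $2c(p)=D(p,q)+D(p,q')-D(q,q')$. After subtracting $c(p)$ from $\beta'_p$ we have $\ell'=\ell$.

If $v$ has endpoints $v^\pm$, let $\Phi v$ be the vector with the same endpoints for which $\beta'_{v^+}(\pi\Phi v)=\beta_{v^+}(\pi v)$. The same identity then holds for $v^-$. This gives every assertion except \eqref{eq:rough}. The Gromov product is given by $2(p|q)_z=\beta_p(z)+\beta_q(z)-\ell(p,q)$. By Gromov hyperbolicity $0\le\min_\pm(p|v^\pm)_{\pi v}\le C$, and similarly in $Y$. Hence
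\begin{equation}\label{eq:buse}
|\beta_p(\pi v)-\beta'_p(\pi\Phi v)|\le C\qquad\text{for all }p.
\end{equation}
Now \eqref{eq:rough} follows from $d(z_1,z_2)=\max_p(\beta_p(z_1)-\beta_p(z_2))$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $f_i:\partial X_i\to\partial Y_i$ be M\"obius homeomorphisms between manifolds with common bounds, and let $v_i\in SX_i$. Along a subsequence, $(X_i,\pi v_i)$ and $(Y_i,\pi\Phi_iv_i)$ converge smoothly to admissible manifolds, and $f_i$ converges to a M\"obius homeomorphism. The conjugacies $\Phi_i$ and the tensors $U$ converge locally uniformly to those of the limit.
\end{lemma}

\begin{proof}
In normal coordinates at the base points the metrics subconverge smoothly on $\R^{n+1}$, and the boundaries become $S^n$. Busemann functions, Gromov products of distinct points and $U$ are limits of quantities attached to large spheres, at a rate controlled by $a$ and $b$. They therefore converge as well. The angle $\vartheta$ between $p$ and $q$ at the base point satisfies $e^{-b(p|q)}\le\sin(\vartheta/2)\le e^{-a(p|q)}$. By \eqref{eq:buse}, $f_i$ changes these Gromov products by a bounded amount. So $f_i$ and $f_i^{-1}$ are equicontinuous, and any limit is M\"obius. The construction of $\Phi$ passes to the limit.
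\end{proof}

\subsection{Regularity of the conjugacy}

We identify neighborhoods of $v$ in $W^u(v)$ and $W^s(v)$ with balls in $E^u_v$ and $E^s_v$ by the exponential maps of the leaves. For small $\xi\in E^u_v$ and $\eta\in E^s_v$ there is a unique time $\Delta=\Delta(\xi,\eta)$ for which $\varphi_\Delta W^s(\xi)$ meets $W^u(\eta)$. Clearly $\Phi$ preserves $\Delta$. Moreover (cf.\ \cite[Appendix B]{Li}),
\begin{equation}\label{eq:temporal}
\Delta(\xi,\eta)=d\alpha(\xi,\eta)+O(\delta^{2+\nu})\qquad\text{if }|\xi|,|\eta|\le\delta .
\end{equation}
Indeed, $\Delta$ is the integral of $\alpha$ around a loop made of four geodesics of the leaves and one orbit segment. This loop has length $O(\delta)$ and lies within $O(\delta^{1+\nu})$ of the parallelogram spanned by $\xi$ and $\eta$, so Stokes' theorem gives \eqref{eq:temporal}.

We also need an estimate for compositions. For an integer $T\ge0$ let $G_T$ denote $\varphi_{-T}$ on the unit ball of $W^u(v)$, written in the above coordinates. Let $\Lambda_0=1$, $e^a\le\Lambda_{j+1}/\Lambda_j\le e^b$ and $\eps<a$. Suppose that along the orbits of this ball the unstable derivative from time $-j$ to time $-T$ has norm at most $Ce^{\eps(T-j)}\Lambda_j/\Lambda_T$. Then
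\begin{equation}\label{eq:comp}
\|G_T\|_{\cC^k}\le C_ke^{\eps T}/\Lambda_T\qquad\text{for every }k.
\end{equation}
To see this, note that $\partial^kG_{j+1}$ is the image of $\partial^kG_j$ under $d\varphi_{-1}$, up to an error $O(\|G_j\|^2_{\cC^{k-1}})$. One concludes by induction on $k$, since $\sum_je^{\eps j}/\Lambda_j<\infty$.

\begin{lemma}\label{lem:rate}
If $X=\HH$, then for every $\eps>0$ the flow of $Y$ satisfies $|d\varphi_T\xi|\ge c_\eps e^{(1-\eps)T}|\xi|$ for $\xi\in E^u$ and $T\ge0$.
\end{lemma}

\begin{proof}
On $SY$ put $L(T)=\sup\|d\varphi_T|_{E^s}\|=\sup\|d\varphi_{-T}|_{E^u}\|$. This function is submultiplicative. So there is $\kappa_0\in[a,b]$ with $e^{-\kappa_0T}\le L(T)\le C_\eps e^{-(\kappa_0-\eps)T}$ for all $\eps>0$. We must show that $\kappa_0\ge1$.

Take $2\eps<\nu a$ and a large integer $T$. Choose $v$ and unit vectors $\eta_0\in E^s_{\varphi_{-T}v}$ and $\xi_0\in E^u_{\varphi_Tv}$ with $d\alpha(\xi_0,d\varphi_{2T}\eta_0)\ge ce^{-2\kappa_0T}$. Let $\sigma=e^{-3\eps T}$, and consider the points $\xi=\varphi_{-T}(\sigma\xi_0)\in W^u(v)$ and $\eta=\varphi_T(\sigma\eta_0)\in W^s(v)$. By \eqref{eq:comp} they have size $O(\sigma e^{-(\kappa_0-\eps)T})$, and they differ from $\sigma\,d\varphi_{-T}\xi_0$ and $\sigma\,d\varphi_T\eta_0$ by $O(\sigma^2e^{-(\kappa_0-\eps)T})$. Therefore \eqref{eq:temporal} gives
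\[
\Delta(\xi,\eta)\ge\sigma^2e^{-2\kappa_0T}\big(c-Ce^{-\eps T}-Ce^{(2\eps-\nu\kappa_0)T}\big).
\]
By \eqref{eq:rough}, the corresponding points of $S\HH$ lie within $Ce^{-T}$ of $\Phi^{-1}v$. Hence $\Delta(\xi,\eta)\le Ce^{-2T}$. Letting $T\to\infty$ we find $\kappa_0\ge1-3\eps$.
\end{proof}

The use of $\Delta$ to differentiate a conjugacy goes back to Feldman and Ornstein \cite{FO}; see also \cite{GRH}. The last part of the next proof is the usual nonstationary linearization, as in \cite{Sa}.

\begin{proposition}\label{prop:reg}
Let $\eps=a\nu/20$, let $\kappa:X\to[a,b]$ be Lipschitz, and put $\Lambda(v,T)=\exp\int_0^T\kappa(\pi\varphi_tv)\,dt$. Suppose that for all $v\in SX$, all $T\ge0$ and all unit vectors $\xi\in E^u_v$ and $\xi'\in E^u_{\Phi v}$,
\begin{equation}\label{eq:conformal}
C_0^{-1}e^{-\eps T}\le\frac{|d\varphi_T\xi|}{\Lambda(v,T)}\le C_0e^{\eps T},\qquad
C_0^{-1}e^{-\eps T}\le\frac{|d\varphi_T\xi'|}{\Lambda(v,T)} .
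\end{equation}
Then $\Phi$ and $\Phi^{-1}$ are uniformly smooth and $\Phi^*\alpha=\alpha$. The estimates depend only on $C_0$, the Lipschitz constant of $\kappa$ and the bounds.
\end{proposition}

\begin{proof}
If $\varphi_Tv_1$ and $\varphi_Tv_2$ are at bounded distance in an unstable leaf, then $\Lambda(v_1,T)\asymp\Lambda(v_2,T)$, because $\kappa$ is Lipschitz. By \eqref{eq:rough} it makes no difference whether this distance is measured in $SX$ or in $SY$. Write $\Phi^u$ and $\Phi^s$ for the restrictions of $\Phi$ to the leaves through $v$, in our coordinates.

Let $\xi\in E^u_v$ with $0<|\xi|\le1$, and let $T$ be the time at which the image of the segment $[0,\xi]$ has length one. Then $e^{aT}|\xi|\le1\le C|\xi|e^{\eps T}\Lambda(v,T)$. The images under $\Phi$ of the ends of this curve are at bounded distance. Flowing back in $SY$ gives
\[
|\Phi^u\xi|\le Ce^{\eps T}/\Lambda(v,T)\le C|\xi|^{1-\nu/10}.
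\]
The same holds for $\Phi^s$. By \eqref{eq:temporal},
\begin{equation}\label{eq:bilinear}
d\alpha(\Phi^u\xi,\Phi^s\eta)=d\alpha(\xi,\eta)+O(\delta^{2+\nu/2})\qquad\text{if }|\xi|,|\eta|\le\delta .
\end{equation}
Choose bases $\xi_i$ and $\eta_j$ of length at most $\delta$ with $d\alpha(\xi_i,\eta_j)=c\delta^2\delta_{ij}$. The last two displays show that, for small $\delta$, the matrix with columns $\Phi^s\eta_j$ has an inverse of norm $O(\delta^{-1-\nu/10})$. Solving \eqref{eq:bilinear} with $\eta=\eta_j$, we obtain a linear map $L_\delta$ with $\Phi^u\xi=L_\delta\xi+O(\delta^{1+\nu/4})$ for $|\xi|\le\delta$. Then $L_\delta-L_{\delta/2}=O(\delta^{\nu/4})$, and summing gives
\begin{equation}\label{eq:C1}
\Phi^u\xi=L^u_v\xi+O(|\xi|^{1+\nu/4})
\end{equation}
with $L^u_v$ uniformly bounded. Define $L^s_v$ in the same way. By \eqref{eq:bilinear} these two maps preserve the pairing $d\alpha$, so their inverses are bounded too. They intertwine the linearized flows. Hence the upper bound in \eqref{eq:conformal} also holds for $\xi'$.

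Now put $\Lambda_T=\Lambda(\varphi_{-T}v,T)$ and $N_T=dG_T(0)^{-1}G_T$. We have $N_{T+1}-N_T=dG_T(0)^{-1}\mathcal R_T\circ G_T$, where $\mathcal R_T$ is uniformly smooth and vanishes to second order at $0$. By \eqref{eq:comp},
\[
\|N_{T+1}-N_T\|_{\cC^k}\le C_ke^{3\eps T}/\Lambda_T .
\]
Thus $N_T$ converges to a uniformly smooth map $N$ with $dN(0)=\mathrm{Id}$. Define $N'_T$ and $N'$ similarly at $\Phi v$. Applying \eqref{eq:C1} at $\varphi_{-T}v$ gives, near $0$,
\[
|N'_T\circ\Phi^u-L^u_vN_T|\le Ce^{\eps T}\Lambda_T\,(e^{\eps T}/\Lambda_T)^{1+\nu/4}\longrightarrow0 .
\]
So $\Phi^u=(N')^{-1}\circ L^u_v\circ N$ on a ball of uniform size. Therefore $\Phi$ is uniformly smooth along the weak unstable leaves and, by symmetry, along the stable leaves.

Journ\'e's lemma \cite{Jo} states that a function that is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. Its estimates are local and depend only on these uniform bounds and on the transversality (see also \cite{Wi}). Hence $\Phi$ is uniformly smooth. So is $\Phi^{-1}$, since $d\Phi$ has a bounded inverse. Finally, $d\Phi$ preserves $\bX$ and $E^u\oplus E^s$, and hence $\alpha$.
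\end{proof}

\subsection{The transport equation without decay}\label{sec:transport}

Let $M$ be admissible. We write $u=\sum_{l\ge0}u_l$ for the fiberwise expansion of $u\in\cC^\infty(SM)$ in spherical harmonics, and $u_{\ge m}=\sum_{l\ge m}u_l$. We regard $u_l$ as a harmonic homogeneous polynomial on the fibers, or as a trace-free symmetric tensor. Then $\bX=\bX_++\bX_-$, where $\bX_\pm$ changes the degree by $\pm1$. Solutions of $\bX_+u_l=0$ are called \emph{conformal Killing tensors}. We use two published results.

\smallskip
\noindent\emph{(Paternain--Salo \cite[Theorem 1.1]{PS}.)} For $\tau\ge1$, $m\ge1$ and $u\in\cC_c^\infty(SM)$,
\begin{equation}\label{eq:PS}
\sum_{l\ge m}l^{2\tau}\|u_l\|_{L^2}^2\le\frac{C_n}{a^2\tau}\sum_{l\ge m+1}l^{2\tau}\|(\bX u)_l\|_{L^2}^2 .
\end{equation}

\noindent\emph{(Dairbekov--Sharafutdinov \cite{DS}.)} On a connected manifold of dimension at least three, a conformal Killing tensor of degree $l$ vanishes identically if its jet of order $6l$ vanishes at one point.

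\begin{lemma}\label{lem:PS}
Let $\Lambda>1+nb$ and $\sigma\in\{0,1\}$. There are $m,k,C$ such that, if $u$ and each of its derivatives are $O(e^r)$, then for every $z\in M$
\[
\int_{SM}e^{-2\Lambda d(z,\cdot)}|u_{\ge m}|^2\le C\int_Me^{-2\Lambda d(z,z')}\big\|(\bX u-\sigma u)_{\ge3}\big\|^2_{\cC^k(S_{z'}M)}\,dz' .
\]
\end{lemma}

\begin{proof}
Let $\chi=\exp(-\Lambda\sqrt{1+d(z,\cdot)^2})$. By the growth assumption and a cutoff, \eqref{eq:PS} applies to $\chi u$. We have
\[
\bX(\chi u)=\chi(\bX u-\sigma u)+(\sigma+\bX\log\chi)\chi u .
\]
The factor $\sigma+\bX\log\chi$ is bounded by $1+\Lambda$ and changes degrees by at most one. Take $m=\tau$, so that $(l+1)^{2\tau}\le e^2l^{2\tau}$ for $l\ge m$. The last term then contributes at most $C\Lambda^2/\tau$ times the left side of \eqref{eq:PS}. It is absorbed if $\tau$ is a large integer.
\end{proof}

The remaining low degrees are controlled by a maximum principle on complex null vectors, which uses the twistor CR structure of LeBrun \cite{LeB}. For a tensor $u$ of pure degree $l$, define the function $\hat u=u(e_1+ie_2)$ on the orthonormal frame bundle. A harmonic homogeneous polynomial is determined by its values on null vectors. So the maximum of $|\hat u|$ over the frames at $z$ is comparable to $|u(z)|$.

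\begin{lemma}\label{lem:max}
Let $u$ have pure degree $l\ge1$ and let $\psi$ be a function on an open subset of $M$. Suppose that $e^\psi|\hat u|$ has a positive local maximum at a frame over $z$, and that $\tr_\Pi\nabla^2\psi\ge-a^2/2$ for every $2$-plane $\Pi$ at $z$. Then at this frame
\[
|\hat u|\le C(1+|d\psi|)\big(|\bX_+u|+|\nabla\bX_+u|\big).
\]
\end{lemma}

\begin{proof}
Let $H_1,H_2$ be the horizontal lifts of $e_1,e_2$, and put $\zeta=e_1+ie_2$ and $Z=H_1+iH_2$. Then $Z\hat u=\widehat{\bX_+u}$. At the maximum we have $u(e,\zeta,\dots,\zeta)=0$ for all $e\perp e_1,e_2$, since $\zeta$ can be varied in the direction of any complex multiple of $e$. Modulo such vectors $R(e_1,e_2)\zeta=iK\zeta$, where $K$ is the curvature of $e_1\wedge e_2$. Hence $[H_1,H_2]\hat u=-ilK\hat u$ at the maximum. Since $\bar ZZ=H_1^2+H_2^2+i[H_1,H_2]$, we obtain
\[
0\ge(H_1^2+H_2^2)(\log|\hat u|+\psi)\ge -lK-\frac{a^2}{2}+\operatorname{Re}\Big(\frac{\bar ZZ\hat u}{\hat u}-\frac{Z\hat u\,\bar Z\hat u}{\hat u^2}\Big).
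\]
Put $q=(|\bX_+u|+|\nabla\bX_+u|)/|\hat u|$. The vanishing of the first derivatives gives $|\bar Z\hat u/\hat u|\le C(q+|d\psi|)$. Thus $a^2/2\le Cq(1+q+|d\psi|)$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:CKT}
A conformal Killing tensor $u$ of positive degree that is bounded near some point $p\in\partial M$ vanishes identically.
\end{lemma}

\begin{proof}
We use the barrier of Anderson and Schoen \cite{AS}. Take a bump function on $S_oM$ that is supported near the direction of $p$ and equals one there. Extend it radially and average it over unit balls with a smooth kernel. The resulting function $\chi$ satisfies $|\nabla^2\chi|\le Ce^{-ar}$. Since $\tr_\Pi\nabla^2r\ge a$, we have $\tr_\Pi\nabla^2(-e^{-ar/2})\ge\frac{a^2}{4}e^{-ar/2}$.

Put $B=\chi-C_1e^{-ar/2}$ with $C_1$ large. Then $\{B>0\}$ is nonempty. On $\{B\ge0\}$ we have $r\ge1$ and $\tr_\Pi\nabla^2B\ge0$, and $u$ is bounded there. Fix a small $\delta>0$. By Lemma~\ref{lem:max}, for every $N>0$ the function $e^{NB-\delta r}|\hat u|$ on $\{B\ge0\}$ takes its maximum where $B=0$. Letting $N\to\infty$ gives $u=0$ on $\{B>0\}$, and so $u=0$ by \cite{DS}.
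\end{proof}

Fix $\lambda\ge0$ and consider the weights
\begin{equation}\label{eq:weights}
W=\eps\,e^{\lambda\max(R-r,0)},\qquad \eps>0,\ R\ge0 .
\end{equation}
We write $A\prec W$ if $|\nabla^kA|\le C_{k,\theta}W^\theta$ for all $k\ge0$ and $\theta\in(0,1)$. In implications between such relations, the constants do not depend on $\eps$ and $R$. If $A$ is uniformly smooth, then by interpolation it suffices to bound its $L^2$ norms over unit balls by $C_\theta W^\theta$.

\begin{proposition}\label{prop:linear}
If $u$ is uniformly smooth on $SM$ and $(\bX u)_{\ge3}\prec W$, then $u_{\ge2}\prec W$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:PS}, with $\Lambda>1+\lambda+nb$, gives $u_{\ge m}\prec W$. We treat $2\le l<m$ by descending induction. At each stage
\[
\bX_+u_l=(\bX u)_{l+1}-\bX_-u_{l+2}\prec W .
\]
The function $\tilde r=\sqrt{1+r^2}$ is convex and has bounded Hessian. Given $\theta$, choose $\psi=\psi(\tilde r)$ with $0\le\psi'\le\lambda$, $\psi''\ge-a^2/4$ and $|\psi+\theta\log W|\le C_\lambda$. For small $\delta>0$ the function $e^{\psi-\delta\tilde r}|\hat u_l|$ attains its maximum. Lemma~\ref{lem:max} bounds this maximum independently of $\delta$, $\eps$ and $R$. Letting $\delta\to0$ gives $|u_l|\le CW^\theta$.
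\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:hyp}}

Let $X=\HH$. By Lemma~\ref{lem:rate} and Proposition~\ref{prop:reg} with $\kappa=1$, the map $\Phi^{-1}$ is uniformly smooth. It preserves $\alpha$, so its homogeneous extension to the cotangent bundles is symplectic. We identify tangent and cotangent bundles by the metrics.

Realize $\HH$ as the hyperboloid in Minkowski space, with coordinates numbered $0,\dots,n+1$. Write $\Phi^{-1}(v)=(x,\dot x)$, where $x$ is even and $\dot x$ is odd in $v\in SY$. Then $\Xi=x+\dot x$ is a future-pointing null vector, and
\[
\bX\Xi=\Xi .
\]
By \eqref{eq:rough}, $\Xi$ and each of its derivatives are $O(e^r)$. Lemma~\ref{lem:PS} therefore shows that $\Xi$ has only finitely many Fourier modes. Let $T=\Xi_l$ be the highest one that does not vanish identically. Then $l\ge1$ and $\bX_+T=0$, so the components $T^0,\dots,T^{n+1}$ are conformal Killing tensors.

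We now complexify the fibers of $TY$. Let $H=g'(v,v)$, and let $\mathcal N=\{H=0,\ v\ne0\}$ be the bundle of null cones.

\begin{lemma}\label{lem:algebraic}
No nonzero homogeneous polynomial $P$ satisfies $P(T^0,\dots,T^n)=0$ on all of $\mathcal N$.
\end{lemma}

\begin{proof}
Suppose that $P$ does, and regard it as a function on complexified Minkowski space that is independent of the last coordinate. There is $p\in S^n$ with $P(1,p)\ne0$. For $z\in Y$ choose $v\in S_zY$, and let $L_z$ be the boost taking the origin of $\HH$ to $x(v)$. By \eqref{eq:rough}, $L_z^{-1}\Xi$ is bounded on $S_zY$, uniformly in $z$. Hence so is $L_z^{-1}\hat T$.

The boost is a symmetric matrix with at most one eigenvalue greater than one. The corresponding eigenvector is $(1,p_z)$, where $p_z\in S^n$ is the direction of $x(v)$. Therefore
\[
\hat T=t\,(1,p_z)+O(1)\qquad\text{for some }t\in\mathbb C .
\]
As $z\to p$ we have $p_z\to p$, by \eqref{eq:rough}. The equation $P(\hat T)=0$ then forces $t$ to be bounded. So $T$ is bounded near $p$, and $T=0$ by Lemma~\ref{lem:CKT}. This is a contradiction.
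\end{proof}

The functions $y^i=\Xi^i/\Xi^0$, $1\le i\le n+1$, are the coordinates of the forward endpoint in $S^n$. Extend $\Xi$ and $y^i$ to be homogeneous of degree zero, and put $s=\sqrt H$. Then $s^l\Xi=T_0+sT_1$, where $T_0$ and $T_1$ are polynomials on the fibers and $T_0=T$ on $\mathcal N$. Consequently
\[
y^i=A^i+sB^i,
\]
where $A^i$ and $B^i$ are rational on the fibers, with denominator $\mathcal D=(T_0^0)^2-H(T_1^0)^2$. The set $\mathcal N'=\mathcal N\cap\{T^0\ne0\}$ is nonempty by Lemma~\ref{lem:algebraic}. On it $\mathcal D\ne0$ and $A^i=T^i/T^0$.

For a function that is smooth in the base variable $z$ and rational in $v$, the differential $(\partial_z,\partial_v)$ makes sense at complex $v$ as a vector in $\mathbb C^{2n+2}$. The Poisson bracket is the standard complex symplectic pairing of these differentials. The next lemma is proved by a Siegel-type counting argument.

\begin{lemma}\label{lem:independent}
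The differentials $dH,dA^1,\dots,dA^n$ are linearly independent at some point of $\mathcal N'$.
\end{lemma}

\begin{proof}
Suppose that their maximal rank on $\mathcal N'$ is $m+1$ with $m<n$, and that it is attained at $(z_0,\zeta_0)$. Trivialize $TY$ near $z_0$ by an orthonormal frame, so that $H$ does not depend on $z$. After multiplication by a power of $\mathcal D$, the minors of size $m+2$ are polynomials on the fibers that vanish on $\mathcal N$. They are therefore divisible by $H$. Pass to Taylor series at $(z_0,\zeta_0)$. On the smooth formal hypersurface $\{H=0\}$ the map $(A^1,\dots,A^n)$ has constant rank $m$. By the formal rank theorem, all the $A^i$ are power series in $m$ suitable coordinates there.

The polynomials $P$ of degree at most $j$ in $n$ variables form a space of dimension at least $j^n/n!$. Requiring $P(A)$ to vanish to order greater than $8lj$ on the formal hypersurface imposes $O(j^m)$ linear conditions. For large $j$ there is thus a nonzero solution $P$. Let
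\[
S=(T^0)^jP(T^1/T^0,\dots,T^n/T^0),
\]
a homogeneous polynomial of degree $N=lj$ on the fibers. The conformal Killing equation says that the bracket with $H$ vanishes on $\mathcal N$, and this property is preserved by products. So the trace-free part of $S$ is a complex conformal Killing tensor. It is nonzero by Lemma~\ref{lem:algebraic}.

Each Taylor coefficient of $S$ in $z-z_0$ of order at most $6N$ is a homogeneous polynomial of degree $N$ whose restriction to the null cone vanishes to order greater than $2N$ at $\zeta_0$. In stereographic coordinates on the projective quadric it becomes a polynomial of degree at most $2N$, so it vanishes on the null cone. By \cite{DS} the trace-free part of $S$ is zero, a contradiction.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:hyp}. The functions $y^i$ are first integrals, and so are their even and odd parts $A^i$ and $sB^i$. Thus $\{H,A^i\}=\{H,B^i\}=0$. The joint level sets of $H$ and $y$ are graphs of multiples of $d\beta'_p$. They are Lagrangian, so $\{y^i,y^j\}=0$. Separating the even and odd parts of this identity gives $\{A^i,A^j\}=-H\{B^i,B^j\}$. These identities are rational in $v$, and so they persist for complex $v$. By Lemma~\ref{lem:independent}, there is a nonempty open set $\mathcal N''\subset\mathcal N'$ on which $dH,dA^1,\dots,dA^n$ span a Lagrangian subspace.

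Let $\mathcal K\ne0$ be a Killing field of $\HH$, and consider $\mu=\langle\mathcal K(x),\dot x\rangle$ on $SY$. This is an odd first integral. It is bilinear in $x$ and $\dot x$, so it has a highest Fourier mode, of some odd degree $k$. Extend $\mu$ to be homogeneous of degree zero. Then $P=s^k\mu$ is a polynomial with $\{H,P\}=0$. Its trace-free part $\mu_k$ is a nonzero conformal Killing tensor, so by \cite{DS} $P\ne0$ on a dense subset of $\mathcal N$.

The Hamiltonian flow of $s\mu$ acts on endpoints by M\"obius transformations. Hence $\{s\mu,y^i\}$ is a polynomial $q^i(y^1,\dots,y^{n+1})$, and
\[
\{P,A^i\}+s\{P,B^i\}=H^{(k-1)/2}q^i(A+sB).
\]
Suppose that $k\ge3$. Separating even and odd parts again, we find that $\{P,A^i\}=0$ on $\mathcal N'$. On $\mathcal N''$, therefore, $dP$ lies in the span of $dH,dA^1,\dots,dA^n$. On $\mathcal N$ these differentials annihilate the Euler vector field $v\cdot\partial_v$, whereas $dP$ takes the value $kP$ on it. So $P=0$ on $\mathcal N''$, a contradiction.

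Thus $k=1$, that is, $\mu$ is a Killing field of $Y$. We have found $(n+1)(n+2)/2$ independent Killing fields, so $Y$ has constant curvature. The curvature is $-1$, because $d\Phi$ preserves the rate of expansion. Then $f$ is a homeomorphism of the round sphere preserving the classical cross ratio, and it extends to an isometry. This proves Theorem~\ref{thm:hyp}.

\subsection{Linearizing the conjugacy}

We return to a general pair $X,Y$, and assume in this subsection that the conclusion of Proposition~\ref{prop:reg} holds. Let $F(z)\in Y$ be the center of mass of $\pi\Phi:S_zX\to Y$ with respect to the round measure. The image of this map has bounded diameter, and $\frac12d(y,\cdot)^2$ has Hessian at least $g'$. So $F$ is uniformly smooth by the implicit function theorem. Define
\[
V(v)=\exp_{F(\pi v)}^{-1}(\pi\Phi v),\qquad u(v)=\langle V(v),dF(v)\rangle,\qquad h=F^*g'-g .
\]
All three are uniformly smooth. On each fiber $V$ is even and has mean zero, and $u$ is odd. We regard $h$ as the function $h(v,v)$ on $SX$, and we put
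\[
Q=\bX u+\tfrac12h,\qquad E(z)=\max_{S_zX}\big(|V|+|\nabla V|+|\nabla^2V|\big).
\]

\begin{lemma}\label{lem:linearize}
Over every point $z\in X$,
\begin{equation}\label{eq:linearized}
|h|\le CE,\qquad |Q|\le CE^2,\qquad |V|\le C\big(\|u_{\ge2}\|_{\cC^1(S_zX)}+E^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be parallel transport from $\pi\Phi v$ to $F(z)$. The Jacobi equation gives, for $\xi\in T_vSX$,
\[
\mathcal P\,d(\pi\Phi)\xi=dF(d\pi\,\xi)+\nabla_\xi V+\mathcal B(V,V)\xi,
\]
with $\mathcal B$ uniformly smooth. For $\xi=\bX$ the left side is the unit vector $\mathcal P\Phi v$. Taking its square norm, we obtain $|h|+|\nabla h|\le CE$ and
\[
h(v,v)+2\langle dF(v),\nabla_\bX V\rangle=O(E^2).
\]
If $|h(z)|>\frac12$, then $E(z)\ge c$ and the remaining inequalities are trivial. Otherwise $dF$ has a bounded inverse at $z$, and the formula for the Christoffel symbols gives $|\nabla dF|\le C|\nabla h|$. Hence $\bX u=\langle\nabla_\bX V,dF(v)\rangle+O(E^2)$, which proves the bound on $Q$.

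For vertical $\xi$, the identity $\Phi^*\alpha=\alpha$ says that $d(\pi\Phi)\xi$ is orthogonal to $\Phi v$. So $\langle\nabla_\xi V,dF(v)\rangle=O(E^2)|\xi|$. With $\nabla^v$ denoting the gradient on $S_zX$, it follows that
\[
(dF)^{\top}V=uv+\nabla^vu+O(E^2).
\]
If $u_1=\langle\mathbf c,v\rangle$, then $u_1v+\nabla^vu_1=\mathbf c$, and the other modes of $u$ contribute terms of mean zero. Since $V$ has mean zero, $\mathbf c=O(E^2)$. As $u_0=0$, the last inequality follows.
\end{proof}

As in \cite{CDS,GL}, we now play the quadratic remainder against a small loss from interpolation.

\begin{lemma}\label{lem:improve}
Let $W$ be as in \eqref{eq:weights}. If $|V|\le W$ on $SX$, then $|V|\le C_\lambda W^{3/2}$, with $C_\lambda$ independent of $\eps$ and $R$.
\end{lemma}

\begin{proof}
We have $V\prec W$, and so $Q\prec W^2$. Since $h$ has degree at most two, $(\bX u)_{\ge3}=Q_{\ge3}$. Proposition~\ref{prop:linear} gives $u_{\ge2}\prec W^2$. Now use \eqref{eq:linearized} with $\theta=3/4$.
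\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $X$ be asymptotically isotropic. Define $\kappa>0$ on $X$ by writing the scalar curvature as $-n(n+1)\kappa^2$. Let $v_i\in SX$ with $\pi v_i\to\infty$, and pass to a limit as in Lemma~\ref{lem:limit}. The limit of $X$ has constant curvature by Schur's lemma. By Theorem~\ref{thm:hyp}, after scaling, the limiting conjugacy is the differential of an isometry. The sequence was arbitrary, so
\begin{equation}\label{eq:asymptotic}
|U(v)-\kappa(z)|+|U(\Phi v)-\kappa(z)|+\operatorname{diam}\pi\Phi(S_zX)\to0\quad\text{as }z=\pi v\to\infty .
\end{equation}
The time that a geodesic spends in a given ball is bounded, so \eqref{eq:asymptotic} implies \eqref{eq:conformal}. Thus $\Phi$ is uniformly smooth, the previous subsection applies, and $V\to0$ at infinity.

We call a tensor \emph{rapidly decreasing} if it and all its derivatives are $O(e^{-\lambda r})$ for every $\lambda$.

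\begin{lemma}\label{lem:rapid}
The fields $V$, $u$, $h$ and $Q$ are rapidly decreasing.
\end{lemma}

\begin{proof}
Fix $\lambda>0$, and choose $\eps$ with $C_\lambda\eps^{1/2}\le e^{-\lambda}$. Since $V$ is bounded and tends to zero, $|V|\le W$ holds for some $R$. Lemma~\ref{lem:improve} gives $|V|\le e^{-\lambda}\eps$ on $\{r\ge R\}$. So $|V|\le W$ also holds with $(\eps,R)$ replaced by $(e^{-\lambda}\eps,R+1)$. Repeating this, we find $V=O(e^{-\lambda r})$. The rest follows from interpolation and \eqref{eq:linearized}.
\end{proof}

\begin{proposition}\label{prop:UC}
The field $V$ vanishes outside a compact set.
\end{proposition}

\begin{proof}
We use the function $w=e^{r-2}-1$ and the other notation of Appendix~\ref{app}. By Lemma~\ref{lem:rapid},
\[
M(\lambda)=\max\big(1,\ \sup\nolimits_{w>0}w^\lambda|V|\big)
\]
is finite. We claim that, with constants $C$ and $N$ independent of $\lambda$,
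\begin{equation}\label{eq:moser}
M(\tfrac32\lambda)\le C\lambda^NM(\lambda)^{3/2}\qquad\text{for all large }\lambda .
\end{equation}
Write $M=M(\lambda)$ and $m(t)=\min(1,Mt^{-\lambda})$, so that $|V|\le Cm(t)$ on $\{w\ge t\}$. Each point $z$ with $w(z)>0$ lies on the boundary of a unit ball contained in $\{w\ge w(z)\}$. Interpolation on this ball gives $E\le C_\theta m(w)^\theta$ for every $\theta<1$. Since $E$ also decays faster than any power of $1+w$, we obtain
\begin{equation}\label{eq:Qbound}
|Q|\le C_\theta\,m(w)^{2\theta}(1+w)^{-1}.
\end{equation}

We apply Theorem~\ref{thm:carleman} to $h$ with the parameter $\Lambda=\frac74\lambda$, so that $\mu=\Lambda(1+w)/w$. Let $v\in S_zX$ satisfy $w(z)>0$ and $|dr(v)|\le C\mu^{-1/2}$. Consider the geodesics issuing from the ball of radius $1/\mu(z)$ about $v$ in $SX$. By Lemma~\ref{lem:geod}, along all of them
\[
w\ge(1-C/\Lambda)w(z)\qquad\text{and}\qquad 1+w\ge ce^{c|s|},
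\]
where $s$ is arclength. The second inequality and Lemma~\ref{lem:rapid} show that each derivative of $Ih$ is bounded on this ball, independently of $v$ and $\Lambda$. The first gives $m(w)\le Cm(w(z))$ along these geodesics. Since $u$ tends to zero, $Ih$ is twice the integral of $Q$. So \eqref{eq:Qbound} yields $|Ih|\le C_\theta m(w(z))^{2\theta}$ on the ball. Interpolating once more,
\[
|\nabla^jIh(v)|\le C\mu^jm(w(z))^{7/4}\qquad(j\le k).
\]
For $w\ge1$ we have $\mu\le2\Lambda$ and $w^\Lambda m(w)^{7/4}\le M^{7/4}$. For $w\le1$ we have $\mu\le2\Lambda/w$, and we may assume that $\Lambda\ge2k$. Theorem~\ref{thm:carleman} therefore provides a one-form $\omega$, tending to zero at infinity, with
\[
|h-d^s\omega|\le C\Lambda^{2k}M^{7/4}w^{-\Lambda}\qquad\text{on }\{w\ge1\}.
\]

Now $\bX(u+\frac12\omega)=Q-\frac12(h-d^s\omega)$. Let $v\in S_zX$ with $w(z)\ge1$ and $dr(v)\ge0$. By convexity, $w/w(z)\ge\max(1,ce^{cs})$ along the forward ray of $v$. Integrating along this ray gives
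\[
|u+\tfrac12\omega|(v)\le C\Lambda^{2k}\big(Mw(z)^{-\lambda}\big)^{7/4}.
\]
Since $u$ and $\omega$ are odd, this holds for every $v\in S_zX$. The form $\omega$ does not contribute to the modes of degree at least two. Interpolation on the sphere $S_zX$ thus gives $\|u_{\ge2}\|_{\cC^1(S_zX)}\le C\lambda^N(Mw^{-\lambda})^{3/2}$. By \eqref{eq:linearized} the same bound holds for $|V|$ on $\{w\ge1\}$. On $\{w\le1\}$ the field $V$ is bounded, and \eqref{eq:moser} follows.

Let $\lambda_j=(3/2)^j\lambda_0$ with $\lambda_0$ large. By \eqref{eq:moser},
\[
\frac{\log M(\lambda_{j+1})}{\lambda_{j+1}}\le\frac{\log M(\lambda_j)}{\lambda_j}+\frac{\log(C\lambda_j^N)}{\lambda_{j+1}},
\]
and the last terms are summable. Hence $M(\lambda_j)\le B^{\lambda_j}$ for some $B$, that is, $|V|\le(B/w)^{\lambda_j}$ for all $j$. So $V=0$ on $\{w>B\}$.
\end{proof}

It remains to extend across a compact set. We use the following theorem of Stefanov, Uhlmann and Vasy \cite[Corollary 1.1]{SUV2}. Let $(M,g)$ be compact, simply connected and nonpositively curved, of dimension at least three, with strictly convex boundary. Let $g_1$ be another metric on $M$ with strictly convex boundary and the same lens data (exit points, exit directions and lengths of the geodesics). Then $g$ and $g_1$ are isometric by a map fixing the boundary pointwise.

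By Proposition~\ref{prop:UC}, $\pi\Phi=F\pi$ over $\{r>R\}$ for some $R$. Differentiating along the flow gives $\Phi=dF$ there, and so $F^*g'=g$ there. Fix $q$ with $r(q)>R$, and consider the diffeomorphism
\[
\Theta=\exp_{F(q)}\circ\,dF_q\circ\exp_q^{-1}:X\to Y .
\]
For $v\in S_qX$ we have $\Theta(\exp_qtv)=\pi\Phi(\varphi_tv)$. Hence $\Theta=F$ on $\{r>R\}$. The metric $g_1=\Theta^*g'$ therefore equals $g$ on $\{r>R\}$. The map $d\Theta^{-1}\circ\Phi$ conjugates the geodesic flows of $g$ and $g_1$, and it is the identity over this set. It follows that $g$ and $g_1$ have the same lens data on the ball $\{r\le R+1\}$.

Let $\Psi$ be a diffeomorphism of this ball that fixes the boundary and satisfies $\Psi^*g_1=g$. It preserves the geodesics normal to the boundary, so it is the identity near the boundary, and we extend it by the identity. Then $\Theta\circ\Psi:X\to Y$ is an isometry. It agrees with $F$ near infinity, so its boundary map is $f$. This proves Theorem~\ref{thm:main}.

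\subsection{Proof of Corollary \ref{cor:cc}}

By Theorem~\ref{thm:main}, a M\"obius homeomorphism is the boundary map of an isometry. It therefore preserves the limiting curvature, and it is smooth and conformal by \cite[Corollary 1.7]{CN}. This proves (i). The renormalized distance between $p$ and $q$ is the limit of $d(z,z')+\log\rho(z)+\log\rho(z')$ as $z\to p$ and $z'\to q$. The cross ratio is an alternating sum of four such distances, so the map in (ii) is M\"obius. Its isometric extension is smooth up to the boundary by \cite[\S3.6]{CN}.

\subsection{Proof of Theorem \ref{thm:pinched}}

Suppose that the theorem fails for a sequence $f_i:\partial X_i\to\partial Y_i$ with common bounds and $\delta_i\to0$. Every pointed limit of the $X_i$ has constant curvature. By Lemma~\ref{lem:limit} and Theorem~\ref{thm:hyp}, the supremum over $SX_i$ of the quantity in \eqref{eq:asymptotic} tends to zero. For large $i$, therefore, \eqref{eq:conformal} holds with $C_0=1$. The estimates of Proposition~\ref{prop:reg}, and hence the constant in Lemma~\ref{lem:improve}, are then independent of $i$. That lemma with $\lambda=0$ gives $\sup|V_i|\le C(\sup|V_i|)^{3/2}$. Since $\sup|V_i|\to0$, we have $V_i=0$ for large $i$. Then $\Phi_i=dF_i$, and $F_i$ is an isometry extending $f_i$. This is a contradiction.

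\appendix

\section{A Carleman estimate for the X-ray transform}\label{app}

In this appendix $X$ is any admissible manifold of dimension $n+1\ge3$. Exponential weights, geodesics nearly tangent to a convex foliation and the weighted solenoidal gauge were introduced into this subject by Uhlmann and Vasy \cite{UV} and by Stefanov, Uhlmann and Vasy \cite{SUV1}. A large-parameter version is due to Vasy \cite{Va}. We need an estimate that is uniform on a noncompact end, and we obtain it by a blow-up argument. Put
\[
w=e^{r-2}-1,\qquad\Omega=\{w>0\},\qquad\psi=\lambda\log w,\qquad\mu=|d\psi|=\lambda\,\frac{1+w}{w}.
\]
Note that $\nabla^2w\asymp(1+w)g$ on $\Omega$. For a symmetric $2$-tensor $h$ let $Ih(v)=\int_\R h(\varphi_sv,\varphi_sv)\,ds$. For a one-form $\omega$ let $d^s\omega$ be its symmetrized covariant derivative, so that $d^s\omega=\bX\omega$ on $SX$.

\begin{theorem}\label{thm:carleman}
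There are constants $k,C,\lambda_0$ with the following property. If $\lambda\ge\lambda_0$ and $h$ is rapidly decreasing, then there is a smooth one-form $\omega$ on $\Omega$, tending to zero as $r\to\infty$, such that
\[
\sup_{w\ge1}w^\lambda|h-d^s\omega|\le C\sup\mu^kw^\lambda|\nabla^jIh(v)| .
\]
The supremum on the right is over $j\le k$ and $v\in S\Omega$ with $|dr(v)|\le C\mu^{-1/2}$.
\end{theorem}

\subsection{The rescaled geometry}

\begin{lemma}\label{lem:geod}
Fix $C_0$ and let $\lambda$ be large. Let $\gamma$ be a unit-speed geodesic with $\gamma(0)=z\in\Omega$ and $|dr(\dot\gamma(0))|\le C_0\mu(z)^{-1/2}$. Put $t=\mu(z)^{1/2}s$ and $q=w(\gamma(s))/w(z)$. Then
\[
q\ge1+\frac{ct^2-C}{\lambda}\qquad\text{and}\qquad 2q\ge\frac{1+w(\gamma(s))}{1+w(z)}\ge ce^{c|s|}.
\]
\end{lemma}

\begin{proof}
At $t=0$ we have $|dq/dt|\le C_0/\lambda$. As long as $q\ge\frac12$ we have $d^2q/dt^2\ge c/\lambda$. This gives the first inequality, and in particular $q\ge\frac12$ throughout, which implies the second. The third holds because $1+w$ satisfies $(1+w)''\ge c(1+w)$ in arclength and has a small logarithmic derivative at $s=0$.
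\end{proof}

We equip $\Omega$ with the metric $G=\mu^2dr^2+\mu\nabla^2r$. Geodesics and $d^s$ continue to refer to $g$. Near $z\in\Omega$ we use the coordinates $r-r(z),Y^1,\dots,Y^n$, where the $Y^j$ are linear functions of normal coordinates with $\sum(dY^j)^2=\nabla^2r$ at $z$. These are uniformly smooth coordinates on a $g$-ball of fixed radius $2c_0$. The \emph{dilated coordinates} at $z$ are
\[
\sigma=\mu(z)(r-r(z)),\qquad y=\mu(z)^{1/2}Y .
\]
The dilation multiplies the components $B^k_{ij}$ of a vector-valued bilinear form by $\mu(z)^{a_k-a_i-a_j}$, where $a_0=1$ and $a_1=\dots=a_n=\frac12$. This factor equals one if $k=0$ and $i,j\ge1$, and it is at most $\lambda^{-1/2}$ otherwise. Hence, as $\lambda\to\infty$,
\begin{equation}\label{eq:model}
G\to d\sigma^2+|dy|^2,\qquad\psi-\psi(z)\to\sigma,
\end{equation}
and the geodesic equation tends to $\ddot\sigma=|\dot y|^2$, $\ddot y=0$. The convergence is smooth on compact subsets of $\R^{n+1}$ and uniform in $z$. In particular, $(\Omega,G)$ is complete and has bounded geometry, uniformly for large $\lambda$. From now on norms refer to $G$ and to these charts.

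Let $D=e^\psi d^se^{-\psi}$, and let $D^*$ be its adjoint. In the limit $D$ has constant coefficients. Its symbol at the frequency $(\tau,\eta)$ is
\[
(\hat D\omega)(\xi,\xi)=\zeta(\xi)\,\omega(\xi)+\omega(\partial_\sigma)|dy(\xi)|^2,\qquad\zeta=(i\tau-1)\,d\sigma+i\eta\cdot dy .
\]
This symbol is injective. Indeed, if $\hat D\omega=0$, then $\xi=\partial_\sigma$ gives $\omega(\partial_\sigma)=0$, and then $\omega=0$. The principal symbol is injective too, so in the limit
\begin{equation}\label{eq:korn}
\|\omega\|_{H^1}\le C\|D\omega\|_{L^2}.
\end{equation}
Take a partition of unity $\sum\chi_i^2=1$ on $\Omega$, subordinate to balls of a large fixed radius $L$, with $\sum|d\chi_i|^2\le C/L^2$. Applying the limiting inequality to each $\chi_i\omega$ and summing, we see that \eqref{eq:korn} holds on $\Omega$ for large $\lambda$.

\subsection{The estimate for solenoidal tensors}

Let $\Sigma\subset T\Omega$ be the set where $|\xi|_G=1$ and $|d\psi(\xi)|<\frac12$. For $\xi\in\Sigma_z$ we have $|\xi|_g\asymp\mu(z)^{-1/2}$. So Lemma~\ref{lem:geod} applies to $\gamma(t)=\exp_z(t\xi)$, with this parameter $t$. For a symmetric $2$-tensor $T$ on $\Omega$ define
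\[
\cA T(\xi)=\int_\R q^{-\lambda}\,T(\dot\gamma,\dot\gamma)\,dt,\qquad q^{-\lambda}=e^{\psi(z)-\psi(\gamma(t))}.
\]
We call a quantity \emph{moderate} if it is bounded by $C((1+|t|)q)^N$ with $C$ and $N$ independent of $\lambda$ and $\xi$. Since $(1+ct^2/\lambda)^\lambda$ increases with $\lambda$, Lemma~\ref{lem:geod} gives
\begin{equation}\label{eq:tail}
((1+|t|)q)^Nq^{-\lambda}\le C_N(1+|t|)^{-2}\qquad\text{for }\lambda\ge\lambda_N .
\end{equation}

Put $\eta=t\xi$, $z'=\exp_z\eta$ and $\eta'=-\exp_{z'}^{-1}z=t\dot\gamma(t)$. We claim that, for $|t|\ge1$, the norm $|\eta'|_G$ and all derivatives of the functions $z'(z,\eta)$, $\eta(z,z')$ and $\eta'(z,z')$ are moderate. Note first that $\mu(z')\le2\mu(z)$, by Lemma~\ref{lem:geod}.

If $d(z,z')\ge c_0$, we use dilated coordinates at both points. The derivatives with respect to $g$ are $O(e^{Cd(z,z')})$, which is moderate by Lemma~\ref{lem:geod}. Passing to dilated coordinates costs powers of $\mu(z)$, and in this case $\mu(z)\le Ct^2$. If $d(z,z')\le c_0$, we use the chart at $z$ for both points. Before dilation,
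\[
\exp_z\eta=z+\eta+B_1(\eta,\eta),\qquad\exp_z^{-1}z'=z'-z+B_2(z'-z,z'-z),
\]
where the coefficients of $B_1$ and $B_2$ are uniformly smooth functions of $(z,\eta)$ and $(z,z')$ respectively. They remain uniformly smooth after dilation, so all the derivatives are bounded by powers of $|t|$. In this chart $G\le C(d\sigma^2+|dy|^2)$ at $z'$. This proves the claim.

\begin{proposition}\label{prop:solenoidal}
There are $k$ and $C$ such that, for large $\lambda$, every smooth bounded $T$ with $D^*T=0$ satisfies $\|T\|_{\cC^0}\le C\|\cA T\|_{\cC^k(\Sigma)}$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:elliptic}
\|T\|_{\cC^1}\le C\big(\|\cA T\|_{\cC^k}+\|T\|_{\cC^0}\big).
\end{equation}
Take an even function $\chi\ge0$ in $\cC_c^\infty(-\frac12,\frac12)$ with $\chi(0)>0$. Identifying vectors and covectors by $G$, put
\[
\mathsf NT(z)=\int_{\Sigma_z}\chi(d\psi(\xi))\,\cA T(\xi)\,\xi\otimes\xi\,d\xi .
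\]
Using an even cutoff, write $\mathsf N=\mathsf N_1+\mathsf N_2$, where $\mathsf N_1$ involves only $|t|\le2$ and $\mathsf N_2$ only $|t|\ge1$.

In $\mathsf N_2$ we change variables from $t\xi$ to $z'$, differentiate in $z$, and change back. No derivative falls on $T$, and by the claim all the resulting factors are moderate. So \eqref{eq:tail} gives $\|\mathsf N_2T\|_{\cC^k}\le C\|T\|_{\cC^0}$ for large $\lambda$.

By the standard computation for normal operators \cite{SU,UV}, $\mathsf N_1$ is a properly supported classical pseudodifferential operator of order $-1$. Its principal symbol at a real covector $\zeta$ is a positive multiple of
\[
T\mapsto\int_{\Sigma_z\cap\ker\zeta}\chi(d\psi(\xi))\,T(\xi,\xi)\,\xi\otimes\xi\,d\xi .
\]
Since $n+1\ge3$, the hyperplanes $\ker\zeta$ and $\ker d\psi$ contain a common line. If $T$ is in the kernel of this symbol, then $T(\xi,\xi)$ therefore vanishes on a nonempty open subset of $\ker\zeta$, and so on all of $\ker\zeta$. If the principal symbol of $D^*$ also annihilates $T$, then $T(\zeta,\cdot)=0$, and so $T=0$. Thus the pair $(\mathsf N_1,D^*)$ is overdetermined elliptic. By \eqref{eq:model}, its symbols converge in the dilated charts to those of the limiting pair, which is elliptic for the same reason. The local elliptic estimate is therefore uniform. Together with the Sobolev embedding it gives \eqref{eq:elliptic}, with $k$ depending only on $n$.

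Suppose that the proposition is false. Then there are $\lambda_i\to\infty$ and $T_i$ with $D^*T_i=0$, $\|T_i\|_{\cC^0}=1$ and $\|\cA T_i\|_{\cC^k}\to0$. Use dilated coordinates at points where $|T_i|\ge\frac12$. By \eqref{eq:elliptic}, a subsequence converges locally uniformly to a bounded tensor $T\ne0$ on $\R^{n+1}$, which satisfies the limiting equation $D^*T=0$. By \eqref{eq:tail} and dominated convergence,
\[
\int_\R e^{-t^2/2}\,T_{(\sigma+t^2/2,\;y+t\theta)}\big((t,\theta),(t,\theta)\big)\,dt=0
\]
for all $(\sigma,y)$ and all $\theta\in S^{n-1}$. These are convolution equations, with the smooth symbols
\[
\hat\cA_\theta T_0=\int_\R e^{(i\tau-1)t^2/2+it\eta\cdot\theta}\,T_0\big((t,\theta),(t,\theta)\big)\,dt .
\]

Fix finitely many $\theta$ such that a quadratic form on $\R^n$ is determined by its values at them. Suppose that at some frequency $T_0$ is annihilated by these $\hat\cA_\theta$ and by $\hat D^*$. Since $i\tau-1\ne0$, there is $\omega$ for which $T_1=T_0-\hat D\omega$ satisfies $T_1(\partial_\sigma,\cdot)=0$. We have $\hat\cA_\theta\hat D=0$, so $\hat\cA_\theta T_1=0$. But $\hat\cA_\theta T_1$ equals $T_1(\theta,\theta)$ times a nonzero Gaussian integral. Hence $T_0=\hat D\omega$, and $\hat D^*T_0=0$ gives $T_0=0$.

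The joint symbol is thus injective at every frequency, so it has smooth local left inverses. It follows that the Fourier transform of $T$ vanishes. This contradicts $T\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:carleman}}

The derivatives of $h$ in dilated coordinates are bounded by its derivatives with respect to $g$, and $\mathrm{vol}_G\asymp\mu^{1+n/2}\mathrm{vol}_g$. So for large $\lambda$ the tensor $w^\lambda h$ belongs to every Sobolev space of $(\Omega,G)$. By \eqref{eq:korn} there is $\omega_0\in H^1$ with $D^*D\omega_0=D^*(w^\lambda h)$. By elliptic regularity $\omega_0$ is smooth, and it is bounded together with its derivatives. Put $\omega=w^{-\lambda}\omega_0$ and
\[
T=w^\lambda h-D\omega_0=w^\lambda(h-d^s\omega).
\]
Then $T$ is bounded, $D^*T=0$, and $|\omega|_g\to0$ as $r\to\infty$. The term $d^s\omega$ integrates to zero along the geodesics in question, so
\[
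\cA T(\xi)=w(z)^\lambda\,|\xi|_g\,Ih(\xi/|\xi|_g),\qquad\xi\in\Sigma_z .
\]
We now apply Proposition~\ref{prop:solenoidal}. Converting between the norms of $G$ and of $g$ costs a fixed power of $\mu$. Since $\mu\ge\lambda$ everywhere and $\mu\le2\lambda$ on $\{w\ge1\}$, the theorem follows after increasing $k$.

\end{document}
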